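\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\gen}{\operatorname{gen}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Endpoint variation along polynomial curves]{Endpoint variation and jump inequalities along polynomial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weak type $L\log\log L$ inequality for the jump and variation operators of the averages and the truncated Hilbert transforms along the moment curve $(u,u^2,\dots,u^d)$, in every dimension. As a consequence, the $L\log\log L$ theorem of Seeger, Tao and Wright for the parabola holds for the maximal function and the maximally truncated Hilbert transform along every polynomial curve. For $d\geq3$ this improves the $L\log L$ estimate of Christ and Stein (Proc. Amer. Math. Soc. (1987)).
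\end{abstract}

\maketitle

\section{Introduction}
A basic question about a family of averages or truncated integrals is how little integrability a function needs for the family to converge almost everywhere. Variation and jump inequalities answer it quantitatively, since they bound the number and the size of the fluctuations of the family at a typical point.

For complex numbers $F_t$ indexed by $\mathcal I\subseteq\R$ and for $1\leq r<\infty$, the $r$-variation is
\[V_r(F_t:t\in\mathcal I)=\sup_{t_0<\dots<t_N}\Big(\sum_{i=1}^N|F_{t_i}-F_{t_{i-1}}|^r\Big)^{1/r}.\]
The jump function $N_\lambda(F_t:t\in\mathcal I)$ is the supremum of those $N$ for which $\mathcal I$ contains points $s_1<t_1\leq s_2<t_2\leq\dots\leq s_N<t_N$ with $|F_{t_i}-F_{s_i}|>\lambda$ for every $i$. We omit $\mathcal I$ when it is $(0,\infty)$. Directly from the definitions,
\begin{equation}\label{eq:elementary}
\lambda N_\lambda(F_t)^{1/2}\leq V_2(F_t),\qquad N_\lambda(F_t+F'_t)\leq N_{\lambda/2}(F_t)+N_{\lambda/2}(F'_t).
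\end{equation}

Inequalities for these quantities were proved by L\'epingle \cite{Lep} for martingales, by Bourgain \cite{Bo} for ergodic averages, and by Campbell, Jones, Reinhold and Wierdl \cite{CJRW} for the Hilbert transform. Jones, Seeger and Wright \cite{JSW} developed the $L^p$ theory for kernels without smoothness. Progress at $p=1$ is recent. For rough homogeneous singular integrals, whose weak type $(1,1)$ is due in general to Seeger \cite{Se}, Lai \cite{Lai} treated the maximal truncations, and Bhojak and Shrivastava \cite{BS} treated the jumps and variations. Weighted, sparse and non-convolution estimates followed \cite{CLW,Wu,LX}. In these works the kernel is a function. Here we carry the method of \cite{BS} over to kernels that are measures on a curve.

\subsection{Averages and Hilbert transforms along curves}
Let $d\geq2$ and $\gamma(u)=(u,u^2,\dots,u^d)$. For $t>0$ put
\[A_tf(x)=\frac1t\int_0^tf(x-\gamma(u))\,du,\qquad H_tf(x)=\int_{|u|>t}f(x-\gamma(u))\,\frac{du}{u}.\]
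Throughout, $\T_t$ stands for either family. The associated maximal operators are bounded on $L^p(\R^d)$ for $1<p<\infty$ by work of Nagel, Rivi\`ere, Stein and Wainger; see \cite{SW}. Jump and variation inequalities hold in the same range, by Jones, Seeger and Wright \cite{JSW}; see also Mirek, Stein and Zorin-Kranich \cite{MSZ}. We shall use the case
\begin{equation}\label{eq:L2}
\sup_{\lambda>0}\big\|\lambda N_\lambda(\T_tg)^{1/2}\big\|_2+\|V_r(\T_tg)\|_2\leq C_{d,r}\|g\|_2,\qquad r>2.
\end{equation}

Less is known near $L^1$. Christ and Stein \cite{CS} proved that the Hilbert transform along $\gamma$ maps $L\log L$ locally to $L^{1,\infty}$. For the parabola, Christ \cite{Ch} obtained weak type estimates on the parabolic Hardy space. Seeger, Tao and Wright \cite{STW} then proved a weak type $L\log\log L$ inequality for the maximal function and the Hilbert transform along the parabola, and more generally for operators associated with curved hypersurfaces. Cladek and Krause \cite{CK} went further for lacunary spherical means.

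The argument of \cite{STW} matches the size of an exceptional set against an $L^2$ estimate. For a curve, the two match when the Fourier transform of arc length decays like $|\xi|^{-1/2}$. The moment curve only has the decay $|\xi|^{-1/d}$. Seeger and Wright \cite{SWr} showed that, for lacunary maximal operators on the Hardy space, a sharp $L^p$-Sobolev estimate can replace the $L^2$ estimate. However, Hardy space bounds do not reach past $L\log L$ for nonnegative functions.

This leaves two questions. Does the $L\log\log L$ theorem hold for curves in dimensions $d\geq3$, where to our knowledge the Orlicz class of \cite{CS} has not been improved? Does it hold for the maximal truncations, jumps and variations, even when $d=2$? We show that the answer to both is yes.

\section{Notation}
We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $d$, and on $r$ when $V_r$ occurs. We fix
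\[\Phi(y)=y\log\log(e^2+y),\qquad \tau=\tfrac{d(d+1)}2,\qquad p=2d,\qquad \tfrac1q=1-\tfrac1p,\]
so that $1<q<2$. For $k\in\Z$ let $\delta_kx=(2^kx_1,2^{2k}x_2,\dots,2^{dk}x_d)$. Then $\delta_k\gamma(u)=\gamma(2^ku)$. For $k,j\in\Z$ consider the grid
\[\D_{k,j}=\big\{\delta_k\big(2^{-j}(a+[0,1)^d)\big):a\in\Z^d\big\}.\]
Its rectangles have sides $2^{ik-j}$, $1\leq i\leq d$, and measure $2^{k\tau-jd}$. We write $\D_k=\D_{k,0}$, and $\E_k$ for the conditional expectation with respect to $\D_k$.

For an integrable function $\psi$ on $\R$, the measure $\mu_k[\psi]$ is defined by
\[\mu_k[\psi]*h(x)=\int h(x-\gamma(2^ku))\psi(u)\,du.\]
The total variation of $\psi$ on $\R$ is denoted by $\|\psi\|_{BV}$.

Fix $\varphi_0\in C_c^\infty(\R^d)$ with $\varphi_0(\xi)=1$ for $|\xi|\leq1$ and $\varphi_0(\xi)=0$ for $|\xi|\geq2$, and put $\varphi(\xi)=\varphi_0(\xi)-\varphi_0(2\xi)$. The operators $\Delta_l^k$ and $\Pi_s^k=\sum_{l\leq s/2}\Delta^k_l$ have the multipliers $\varphi(2^{-l}\delta_k\xi)$ and $\varphi_0(2^{-\lfloor s/2\rfloor}\delta_k\xi)$, respectively.

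\section{Main results of the paper}
\begin{theorem}\label{thm:main}
Let $d\geq2$ and $f\in L^1(\R^d)$, and let $\T_t$ be $A_t$ or $H_t$. For all $\alpha,\lambda>0$,
\begin{equation}\label{eq:jump}
\big|\{x\in\R^d:\lambda N_\lambda(\T_tf(x))^{1/2}>\alpha\}\big|\lesssim\int\Phi\Big(\frac{|f|}{\alpha}\Big)dx.
\end{equation}
For every $r>2$ we also have
\begin{equation}\label{eq:var}
\big|\{x\in\R^d:V_r(\T_tf(x))>\alpha\}\big|\lesssim\int\Phi\Big(\frac{|f|}{\alpha}\Big)dx.
\end{equation}
\end{theorem}

The moment curve controls all polynomial curves. Let $(U_x)_{x\in\R^m}$ be a jointly measurable, measure preserving action on a $\sigma$-finite space $(X,\nu)$. Let $P:\R\to\R^m$ be a polynomial of degree at most $d$ with $P(0)=0$. Define
\begin{align*}
A^P_tf(\omega)&=\frac1t\int_0^tf(U_{-P(u)}\omega)\,du,\\
H^P_tf(\omega)&=\int_t^1\big[f(U_{-P(u)}\omega)-f(U_{-P(-u)}\omega)\big]\frac{du}{u}.
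\end{align*}
Thus $H^P_{t}f-H^P_{t'}f$ is the Hilbert transform along $P$ truncated to $t<|u|<t'$. The main example is $X=\R^m$ with the action by translations.

\begin{theorem}\label{thm:poly}
The inequalities \eqref{eq:jump} and \eqref{eq:var} hold on $(X,\nu)$ for $A^P_t$ and $H^P_t$, with constants independent of $m$, of the action and of the coefficients of $P$. In particular,
\[\nu\Big\{\sup_{t>0}|A^P_tf|+\sup_{0<t<t'}|H^P_tf-H^P_{t'}f|>\alpha\Big\}\lesssim\int_X\Phi\Big(\frac{|f|}{\alpha}\Big)d\nu.\]
If $\int\Phi(|f|)\,d\nu<\infty$, then $A^P_tf$ and $H^P_tf$ converge almost everywhere as $t\to0$ and as $t\to\infty$.
\end{theorem}

For the parabola, the bounds for the maximal average and for the untruncated Hilbert transform are those of \cite{STW}. We do not address whether the factor $\log\log$ can be lowered.

\section{Methodology of the proof of Theorem \ref{thm:main}}
The plan comes from Bhojak and Shrivastava \cite{BS}. One sorts the bad function by the number $s$ of scales that separate it from the kernel. For fixed $s$ one proves a single norm inequality, which decays geometrically in $s$ and survives arbitrary changes of sign of the bad pieces. The Rademacher--Menshov theorem turns this into a bound for the $2$-variation. The price is the logarithm of the number of overlapping scales, and the points where too many scales overlap are discarded. This use of the Rademacher--Menshov theorem goes back to Krause and Lacey \cite{KL}, and Lai \cite{Lai} applied it to rough kernels.

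For a measure on a curve, the Calder\'on--Zygmund pieces give no such decay. We use instead a stopping time of the kind introduced by Christ \cite{Ch}, which removes mass that is too concentrated at a given scale. Following Seeger and Wright \cite{SWr}, we estimate the rest by a sharp Sobolev inequality. For the moment curve this inequality is a theorem of Ko, Lee and Oh \cite{KLO}.

If the function has height $2^n$, the resulting bound loses a power of $n$. The decay in $s$ absorbs this loss while $n\lesssim2^{\eta s}$, and larger values of the function are estimated in $L^1$. This balance, which produces the iterated logarithm, is that of \cite{STW}.

To join the two arguments, we let the stopping rule depend on the height of the function. This gives the packing estimate in Lemma \ref{lem:stop}(iii). It allows a number of overlapping scales that is doubly exponential in $s$, and the decay can still pay for the logarithm of that number.

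We now state the three tools. The first is the variational Rademacher--Menshov theorem \cite{LL,DOP}, which we need in $L^q$.

\begin{lemma}\label{lem:RM}
Let $N=2^a$. Suppose that $\|\sum_{i=1}^N\varepsilon_i\Psi_i\|_q\leq B$ for all signs $\varepsilon_i=\pm1$. Then
\[\Big\|V_2\Big(\sum_{i\leq N'}\Psi_i:0\leq N'\leq N\Big)\Big\|_q\lesssim(a+1)B.\]
\end{lemma}
\begin{proof}
Every interval in $\{1,\dots,N\}$ is a disjoint union of dyadic intervals $J$, with at most two of each length. By Minkowski's inequality, the variation is therefore at most
\[\sqrt2\sum_{b=0}^a\Big(\sum_{|J|=2^b}\Big|\sum_{i\in J}\Psi_i\Big|^2\Big)^{1/2}.\]
By Khintchine's inequality, each of the $a+1$ square functions has $L^q$ norm $\lesssim B$.
\end{proof}

The second is a standard splitting; compare \cite[Lemma 1.3]{JSW} and the numerical inequality for short jumps in \cite{BS}.

\begin{lemma}\label{lem:grid}
Let a locally finite set $\mathcal U$ divide an interval $\mathcal I$ into closed intervals $I$. Then
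\[V_2(F_t:t\in\mathcal I)\leq V_2(F_t:t\in\mathcal U)+2\Big(\sum_IV_2(F_t:t\in I)^2\Big)^{1/2}.\]
\end{lemma}
\begin{proof}
Fix a partition. Cut each of its intervals that meets $\mathcal U$ at the first and the last point of $\mathcal U$ that it contains. The middle parts contribute at most $V_2(F_t:t\in\mathcal U)$. The left parts and the uncut intervals do not overlap, and each lies in a single $I$. The same holds for the right parts. Now apply Minkowski's inequality.
\end{proof}

The third is the norm inequality. Let $n\geq1$. Call a family $(h_k)_{k\in\Z}$ of integrable functions, finitely many of them nonzero, \emph{$n$-admissible} if
\begin{equation}\label{eq:adm}
|h_k|\leq2^{n+1},\qquad\frac1{|S|}\int_S|h_k|\leq2^{\tau+2+j}\quad\text{for all }j\geq0,\ S\in\D_{k+1,j}.
\end{equation}
These conditions involve only $|h_k|$, so they are unaffected by signs.

\begin{lemma}\label{lem:key}
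Let $n,s\geq1$, let $(h_k)$ be $n$-admissible, and let $\psi$ be supported in $[-1,1]$. Put
\[B=\|\psi\|_{BV}\,(n+s)^2\,2^{-\frac{s}{2p}}\Big(\sum_k\|h_k\|_1\Big)^{1/q}.\]
\begin{enumerate}[\upshape(a)]
\item We have $\|\Pi_s^kh_{k-s}\|_\infty\lesssim1$ for every $k$.
\item We have $\big\|\sum_k\mu_k[\psi]*(I-\Pi^k_s)h_{k-s}\big\|_q\lesssim B$.
\item If $\E_kh_k=0$ for every $k$, then $\big\|\sum_k\mu_k[\psi]*h_{k-s}\big\|_q\lesssim B$.
\end{enumerate}
\end{lemma}

Lemma \ref{lem:key} is proved in Appendix \ref{app}. The only substantial results that we quote are \eqref{eq:L2} and Theorem \ref{thm:KLO} below.

\section{Proof of Theorem \ref{thm:main}}
By homogeneity we take $\alpha=1$. The first coordinate of $\gamma(u)$ is $u$, so Fubini's theorem gives $\int_Q\int_\R|f(x-\gamma(u))|\,du\,dx\leq\|f\|_1$ for each unit cube $Q$. Thus, for almost every $x$, $\T_tf(x)$ is defined for all $t>0$.

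Suppose that $f^{(i)}\to f$ almost everywhere and $|f^{(i)}|\leq|f|$. Then, for almost every $x$, we have $\T_tf^{(i)}(x)\to\T_tf(x)$ for all $t$. Both $V_r$ and $N_\lambda$ are lower semicontinuous under pointwise convergence. By Fatou's lemma, uniform weak type bounds for the $f^{(i)}$ pass to $f$. We may therefore assume that $f$ is bounded and has compact support.

\begin{lemma}\label{lem:stop}
Up to a null set, $\{|f|>1\}$ is a disjoint union of sets $\Omega_k$, $k\in\Z$, which are empty for large $k$, such that $f_k=f\chi_{\Omega_k}$ has the following properties.
\begin{enumerate}[\upshape(i)]
\item There is a set $E$ with $|E|\lesssim\|f\|_1$ such that $f_k(x-\gamma(u))=0$ whenever $x\notin E$ and $|u|\leq2^k$.
\item For all $k\in\Z$, $j\geq0$ and $S\in\D_{k+1,j}$,
\[\frac1{|S|}\int_S\sum_{k'\leq k}|f_{k'}|\leq2^{j+1}.\]
\item For $n\geq1$, let $\mathcal R_k(n)$ consist of those $R\in\D_k$ that meet $\Omega_k\cap\{|f|\leq2^n\}$. Then
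\[\sum_k\sum_{R\in\mathcal R_k(n)}|R|\leq2^{n(d-1)}\|f\|_1.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an integer $J\geq1$ with $\|f\|_\infty\leq2^J$, and put $Y_j=\{|f|>2^j\}$. We run through $k\in\Z$ in decreasing order and, for each $k$, through $j=0,\dots,J-1$. We keep track of a set $Z$, initially equal to $Y_0$. At step $(k,j)$ we select every $S\in\D_{k,j}$ for which $Z_S=S\cap Y_j\cap Z$ satisfies
\begin{equation}\label{eq:heavy}
\int_{Z_S}|f|>2^j|S|=2^{k\tau-j(d-1)},
\end{equation}
and we remove these sets $Z_S$ from $Z$. Nothing can be selected when $k$ is large, so the procedure has a first step. The sets $Z_S$ of the selected rectangles are pairwise disjoint. Let $\Omega_k$ be the union of those removed at the steps $(k,j)$, $0\leq j<J$.

After step $(k,j)$, and at all later times,
\begin{equation}\label{eq:light}
\int_{S\cap Y_j\cap Z}|f|\leq2^j|S|\qquad\text{for every }S\in\D_{k,j}.
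\end{equation}
For $j\geq J$ this is trivial. Let $Z_\infty$ be the set of points that are never removed. By \eqref{eq:light} with $j=0$, we have $\E_k(|f|\chi_{Z_\infty})\leq1$ for all $k$. Letting $k\to-\infty$ gives $|f|\leq1$ almost everywhere on $Z_\infty\subseteq Y_0$. Hence $Z_\infty$ is null.

When all steps with first index at least $k+1$ are complete, $Z$ contains $\bigcup_{k'\leq k}\Omega_{k'}$. Since $|f|\leq2^j$ off $Y_j$, (ii) follows from \eqref{eq:light}.

For (i), let $E$ be the union of the sets $S+\gamma([-2^k,2^k])$, taken over all selected rectangles $S\in\D_{k,j}$. Such a set is the image under $\delta_k$ of a subset of an $O(2^{-j})$-neighbourhood of an arc of bounded length. Its measure is therefore $\lesssim2^{k\tau-j(d-1)}<\int_{Z_S}|f|$. Summing over $S$ gives $|E|\lesssim\|f\|_1$.

Finally, let $R\in\mathcal R_k(n)$. Then $R$ contains a point of some $Z_S$, with $S\in\D_{k,j}$ selected, at which $2^j<|f|\leq2^n$. Hence $j<n$ and $S\subseteq R$. By \eqref{eq:heavy},
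\[|R|=2^{k\tau}\leq2^{n(d-1)}\int_{Z_S}|f|.\]
Different rectangles $R$ give different rectangles $S$, and (iii) follows.
\end{proof}

By the limiting argument above, we may replace $f_k$ by $0$ for all $k$ below an arbitrary threshold, provided that our bounds do not depend on the threshold. All sums over $k$ are then finite. The function to be estimated is $g+b$, where
\[g=f\chi_{\{|f|\leq1\}}+\sum_k\E_kf_k,\qquad b=\sum_kb_k,\qquad b_k=f_k-\E_kf_k.\]
Lemma \ref{lem:stop}(ii) with $j=0$ gives
\begin{equation}\label{eq:avg}
\E_k\Big(\sum_{k'\leq k}|f_{k'}|\Big)\leq2^{\tau+1}.
\end{equation}
Since $\D_{k'}$ refines $\D_k$ for $k'\leq k$, we obtain
\[\Big\|\sum_k\E_k|f_k|\Big\|_2^2\leq2\sum_k\int\E_k|f_k|\cdot\E_k\Big(\sum_{k'\leq k}|f_{k'}|\Big)\lesssim\|f\|_1.\]
Thus $\|g\|_2^2\lesssim\|f\|_1\lesssim\int\Phi(|f|)$, and \eqref{eq:L2} takes care of $g$. In view of \eqref{eq:elementary} and $V_r\leq V_2$, both \eqref{eq:jump} and \eqref{eq:var} will follow from
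\begin{equation}\label{eq:bad}
\big|\{x\notin E:V_2(\T_tb(x))>\tfrac14\}\big|\lesssim\int\Phi(|f|).
\end{equation}

Write $\T_th(x)=\int h(x-\gamma(u))w_t(u)\,du$, where $w_t(u)$ is $t^{-1}\chi_{\{0<u<t\}}$ or $u^{-1}\chi_{\{|u|>t\}}$. Let $\T_t^{\leq k}$ and $\T_t^{>k}$ be the parts of this integral over $|u|\leq2^k$ and $|u|>2^k$. By Lemma \ref{lem:stop}(i), for $x\notin E$,
\begin{equation}\label{eq:split}
\T_tb(x)=-\sum_k\T_t^{\leq k}\E_kf_k(x)+\sum_k\T_t^{>k}b_k(x).
\end{equation}

The first sum is easy. The function $h=\E_kf_k$ is constant on the rectangles of $\D_k$, so
\[\|h(\cdot-\gamma(u))-h\|_1\lesssim2^{-k}|u|\,\|f_k\|_1\qquad\text{for }|u|\leq2^k.\]
As functions of $t$, the quantities $w_t(u)$ and $\int_{|u|\leq2^k}w_t(u)\,du$ have $1$-variation at most $2/|u|$ and $1$, respectively. Hence
\[V_1(\T_t^{\leq k}h(x))\leq|h(x)|+2\int_{|u|\leq2^k}|h(x-\gamma(u))-h(x)|\,\frac{du}{|u|}.\]
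The right side has $L^1$ norm $\lesssim\|f_k\|_1$. So the $1$-variation of the first sum in \eqref{eq:split} has $L^1$ norm $\lesssim\|f\|_1$.

For the second sum, put
\[G^\pm_t(x)=\sum_k\int_{\max(t,2^k)}^\infty b_k(x-\gamma(\pm u))\,\frac{du}u.\]
By Fubini's theorem,
\[\sum_kH_t^{>k}b_k=G_t^+-G_t^-,\qquad\sum_kA_t^{>k}b_k=\int_0^1(G^+_{\theta t}-G^+_t)\,d\theta.\]
In both cases the $2$-variation is at most $2V_2(G_t^+)+V_2(G_t^-)$. We treat $G_t=G_t^+$. The argument for $G_t^-$ is the same, with every cutoff $\psi(u)$ below replaced by $\psi(-u)$.

Let $\psi_*(u)=u^{-1}\chi_{(1/2,1]}(u)$ and $\psi_{k,t}(u)=\psi_*(u)\chi_{\{2^ku>t\}}$. Then
\[G_t=\sum_{s\geq1}\sum_k\mu_k[\psi_{k,t}]*b_{k-s}.\]
Set
\[\eta=\frac1{20p},\qquad n_s=\lceil2^{\eta s}\rceil,\qquad f_k^s=f_k\chi_{\{|f|\leq2^{n_s}\}},\qquad b_k^s=f^s_k-\E_kf^s_k,\]
and define
\[G^s_t=\sum_k\mu_k[\psi_{k,t}]*b^s_{k-s},\qquad W_s=\sum_k\mu_k[\psi_*]*|b_{k-s}-b^s_{k-s}|.\]
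Then $V_1(G_t-\sum_sG^s_t)\leq\sum_sW_s$, and
\begin{equation}\label{eq:high}
\sum_{s\geq1}\|W_s\|_1\leq2\int|f|\cdot\#\{s\geq1:2^{n_s}<|f|\}\lesssim\int\Phi(|f|).
\end{equation}
This is the only step that needs more than $f\in L^1$.

Lemma \ref{lem:grid} with $\mathcal U=\{2^K:K\in\Z\}$ gives $V_2(G_t^s)\leq2\mathcal S_s+\mathcal L_s$, where
\[\mathcal S_s=\Big(\sum_kV_2(G^s_t:t\in[2^{k-1},2^k])^2\Big)^{1/2},\qquad\mathcal L_s=V_2(G^s_{2^K}:K\in\Z)\]
measure the short and the long jumps. We shall prove that
\begin{equation}\label{eq:short}
\|\mathcal S_s\|_q\lesssim2^{-\eta s/p}\|f\|_1^{1/q},
\end{equation}
and that there are sets $X_s$ with
\begin{equation}\label{eq:long}
|X_s|\lesssim2^{-s}\|f\|_1,\qquad\|\mathcal L_s\|_{L^q(\R^d\setminus X_s)}\lesssim2^{-7\eta s}\|f\|_1^{1/q}.
\end{equation}
These estimates imply \eqref{eq:bad}. Indeed, $\bigcup_sX_s$ has measure $\lesssim\|f\|_1$. On its complement, $\sum_s(2\mathcal S_s+\mathcal L_s)$ has $L^q$ norm $\lesssim\|f\|_1^{1/q}$. We apply Chebyshev's inequality in $L^q$ to this sum, and in $L^1$ to $\sum_sW_s$ and to the variation of the first sum in \eqref{eq:split}.

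Fix $s\geq1$ from now on. By Lemma \ref{lem:stop}(ii) and \eqref{eq:avg}, the family $(b_k^s)_k$ is $n_s$-admissible. Moreover, $\E_kb^s_k=0$ and $\|b^s_k\|_1\leq2\|f_k\|_1$. The factor that appears in Lemma \ref{lem:key} satisfies
\begin{equation}\label{eq:gain}
(n_s+s)^22^{-\frac s{2p}}\lesssim2^{2\eta s}2^{-10\eta s}=2^{-8\eta s}.
\end{equation}

\subsection{Estimate for short jumps}
Fix $k$, and write $h=b^s_{k-s}$ and $M=n_s$. Divide $(1/2,1]$ into $M$ intervals $I_i$ of equal length, and put $\psi_i=\psi_*\chi_{I_i}$. Then $\|\psi_i\|_{BV}\lesssim1$ and $\|\psi_i\|_1\leq1/M$.

For $t\in[2^{k-1},2^k]$, only the $k$-th term of $G^s_t$ depends on $t$. Its increment across $2^kI_i$ is $-\mu_k[\psi_i]*h$, and its $1$-variation on that interval is at most $\mu_k[\psi_i]*|h|$. By Lemma \ref{lem:grid},
\begin{align*}
V_2(G^s_t:t\in[2^{k-1},2^k])&\leq\sum_{i=1}^M|\mu_k[\psi_i]*h|+2\Big(\sum_{i=1}^M(\mu_k[\psi_i]*|h|)^2\Big)^{1/2}\\
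&\leq\Sigma_1+2\Sigma_2,
\end{align*}
where, since $q<2$, we may take
\begin{align*}
\Sigma_1&=\sum_{i=1}^M|\mu_k[\psi_i]*h|+2\sum_{i=1}^M\big|\mu_k[\psi_i]*(I-\Pi_s^k)|h|\big|,\\
\Sigma_2&=\Big(\sum_{i=1}^M\big|\mu_k[\psi_i]*\Pi_s^k|h|\big|^q\Big)^{1/q}.
\end{align*}

\subsubsection{Estimate for $\Sigma_1$}
We apply Lemma \ref{lem:key} to families with one nonzero member, using part (c) for $h$ and part (b) for $|h|$. By \eqref{eq:gain},
\[\|\Sigma_1\|_q\lesssim M2^{-8\eta s}\|f_{k-s}\|_1^{1/q}\lesssim2^{-7\eta s}\|f_{k-s}\|_1^{1/q}.\]

\subsubsection{Estimate for $\Sigma_2$}
By Lemma \ref{lem:key}(a), $\Pi^k_s|h|$ is bounded by a constant. Its $L^1$ norm is $\lesssim\|f_{k-s}\|_1$. Young's inequality gives
\[\|\Sigma_2\|_q^q\leq M\cdot M^{-q}\big\|\Pi_s^k|h|\big\|_q^q\lesssim M^{1-q}\|f_{k-s}\|_1.\]
Since $(q-1)/q=1/p$, this says that $\|\Sigma_2\|_q\lesssim2^{-\eta s/p}\|f_{k-s}\|_1^{1/q}$.

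We now bound the $\ell^2$ norm in the definition of $\mathcal S_s$ by the $\ell^q$ norm and sum in $k$. This proves \eqref{eq:short}.

\subsection{Estimate for long jumps}
Let $\mathcal R$ be the union of the collections $\mathcal R_k(n_s)$ over the finitely many $k$ in use. For $R\in\mathcal R_k(n_s)$ with centre $c_R$, put $k(R)=k+s$ and
\begin{gather*}
F_R=\mu_{k(R)}[\psi_*]*(b^s_k\chi_R),\\
R^\circ=c_R+\delta_{k(R)}[-2,2]^d,\qquad R^*=c_R+\delta_{k(R)}[-6,6]^d.
\end{gather*}
The function $F_R$ vanishes outside $R^\circ$, and
\begin{equation}\label{eq:partial}
G^s_{2^K}=\sum_{R\in\mathcal R:\,k(R)>K}F_R.
\end{equation}

\subsubsection{Ordering the rectangles}
Define the generation of $R\in\mathcal R$ by
\[\gen(R)=\#\{Q\in\mathcal R:Q^*\supseteq R^*\}.\]
We claim that
\begin{equation}\label{eq:order}
Q^\circ\cap R^\circ\neq\emptyset\ \text{ and }\ k(Q)<k(R)\quad\Longrightarrow\quad\gen(Q)>\gen(R).
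\end{equation}
Indeed, $\delta_{k(Q)}[-1,1]^d\subseteq\delta_{k(R)}[-\frac12,\frac12]^d$. Hence both $c_Q-c_R$ and the set $Q^*-c_Q$ lie in $\delta_{k(R)}[-3,3]^d$. So $Q^*$ is a proper subset of $R^*$, and \eqref{eq:order} follows.

Put
\[N=2^{s(\tau+1)+n_s(d-1)},\qquad X_s=\Big\{x:\sum_{R\in\mathcal R}\chi_{R^*}(x)>N\Big\}.\]
We have $|R^*|=12^d2^{s\tau}|R|$. Chebyshev's inequality and Lemma \ref{lem:stop}(iii) give $|X_s|\lesssim2^{-s}\|f\|_1$, which is the first half of \eqref{eq:long}.

Let $\Psi_i=\sum_{\gen(R)=i}F_R$, and fix $x\notin X_s$. Every $R$ with $x\in R^\circ$ has $\gen(R)\leq N$. For $K\in\Z$ let
\[N_K=\max\{\gen(R):x\in R^\circ,\ k(R)>K\},\]
with $N_K=0$ if there is no such $R$. By \eqref{eq:order}, a rectangle $R$ with $x\in R^\circ$ satisfies $k(R)>K$ if and only if $\gen(R)\leq N_K$. So \eqref{eq:partial} becomes $G^s_{2^K}(x)=\sum_{i\leq N_K}\Psi_i(x)$. Since $N_K$ is monotone in $K$, we conclude that
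\begin{equation}\label{eq:LRM}
\mathcal L_s(x)\leq V_2\Big(\sum_{i\leq N'}\Psi_i(x):0\leq N'\leq N\Big),\qquad x\notin X_s.
\end{equation}

\subsubsection{Signed sums}
For any signs $\varepsilon_i$, we have
\[\sum_{i=1}^N\varepsilon_i\Psi_i=\sum_k\mu_k[\psi_*]*h_{k-s},\qquad h_k=\sum_{\substack{R\in\mathcal R_k(n_s)\\ \gen(R)\leq N}}\varepsilon_{\gen(R)}\,b_k^s\chi_R.\]
Here $|h_k|\leq|b_k^s|$ and $\E_kh_k=0$. Lemma \ref{lem:key}(c) and \eqref{eq:gain} give
\[\Big\|\sum_{i=1}^N\varepsilon_i\Psi_i\Big\|_q\lesssim2^{-8\eta s}\|f\|_1^{1/q}.\]
Since $\log_2N\lesssim2^{\eta s}$, Lemma \ref{lem:RM} and \eqref{eq:LRM} yield the second half of \eqref{eq:long}. Theorem \ref{thm:main} is proved.\qed

\section{Proof of Theorem \ref{thm:poly}}
We use Calder\'on's transference argument \cite{Cal}, and we may assume that $f\in L^1(X)$. Write $P=L\circ\gamma$ with $L:\R^d\to\R^m$ linear. Fix $T,\rho>0$, and put $\rho_T=\max_{|u|\leq T}|\gamma(u)|$. For $\omega\in X$ define
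\[F_\omega(x)=f(U_{Lx}\omega)\chi_{\{|x|\leq\rho+\rho_T\}},\qquad x\in\R^d.\]
If $|x|\leq\rho$ and $t,t'\leq T$, then
\begin{gather*}
A^P_tf(U_{Lx}\omega)=A_tF_\omega(x),\\
(H^P_t-H^P_{t'})f(U_{Lx}\omega)=(H_t-H_{t'})F_\omega(x).
\end{gather*}

Let $\mathcal V_T$ denote $\lambda N_\lambda^{1/2}$ or $V_r$ of one of the families $A^P_tf$, $H^P_tf$, restricted to $t\in(0,T]$. We apply Theorem \ref{thm:main} to $F_\omega$ and integrate in $\omega$. Since the action preserves $\nu$, this gives
\[\rho^d\,\nu\{\mathcal V_T>\alpha\}\lesssim(\rho+\rho_T)^d\int_X\Phi(|f|/\alpha)\,d\nu.\]
Letting $\rho\to\infty$ and then $T\to\infty$ proves the first assertion.

The maximal inequality follows from the bounds
\[\sup_t|A^P_tf|\leq|A^P_1f|+V_3(A^P_tf),\qquad\sup_{t<t'}|H^P_tf-H^P_{t'}f|\leq V_3(H^P_tf),\]
together with $\|A^P_1f\|_1\leq\|f\|_1$. Finally, suppose that $\int\Phi(|f|)\,d\nu<\infty$. Letting $\alpha\to\infty$ shows that both $3$-variations are finite almost everywhere. A family with finite $3$-variation has limits at $0$ and at $\infty$.\qed

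\appendix
\section{Smoothing estimates for measures on the moment curve}\label{app}

\subsection*{The theorem of Ko, Lee and Oh}
The following result is due to Pramanik and Seeger \cite{PS} for $d=3$, where it relies on the decoupling theorem of Bourgain and Demeter \cite{BD}. It is due to Beltran, Guo, Hickman and Seeger \cite{BGHS} for $d=4$, and to Ko, Lee and Oh in general.

\begin{theorem}[{\cite[Theorem 1.1]{KLO}}]\label{thm:KLO}
Let $d\geq3$. Let $\Gamma$ be a smooth curve in $\R^d$, defined on a compact interval, with $\det(\Gamma',\dots,\Gamma^{(d)})\neq0$ everywhere. Let $\psi_0$ be smooth and supported in the interior of that interval. If $2(d-1)<\mathsf p<\infty$, then
\[F\mapsto\int F(\cdot-\Gamma(u))\psi_0(u)\,du\]
is bounded from $L^{\mathsf p}(\R^d)$ to the Sobolev space $L^{\mathsf p}_{1/\mathsf p}(\R^d)$.
\end{theorem}

We take $\Gamma=\gamma$ and $\mathsf p=p$, and we fix $\psi_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. A convolution operator has the same norm on $L^p$ and on $L^q$. So, for $l\geq1$,
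\begin{equation}\label{eq:KLO}
\|\mu_0[\psi_0]*F\|_q\lesssim2^{-l/p}\|F\|_q\quad\text{if}\quad\operatorname{supp}\widehat F\subseteq\{2^{l-2}\leq|\xi|\leq2^{l+2}\}.
\end{equation}
For $d=2$, \eqref{eq:KLO} follows by interpolating the trivial $L^1$ bound with the $L^2$ bound $2^{-l/2}$ given by van der Corput's lemma.

Sharp truncations cost only a factor $l$.

\begin{lemma}\label{lem:BV}
If $\psi$ is supported in $[-1,1]$, then for $k\in\Z$ and $l\geq1$,
\[\|\mu_k[\psi]*\Delta^k_lh\|_q\lesssim l\,2^{-l/p}\|\psi\|_{BV}\|\Delta^k_lh\|_q.\]
\end{lemma}
\begin{proof}
After composing with $\delta_k$ we may take $k=0$. We also normalise $\|\psi\|_{BV}=1$, and we write $F=\Delta^0_lh$. Choose a Schwartz function $\phi$ on $\R$ with $\int\phi=1$ and $\operatorname{supp}\widehat\phi\subseteq[-\frac14,\frac14]$. Put $\tilde\psi=\psi*2^l\phi(2^l\cdot)$, so that
\[\psi=\psi_0\tilde\psi+\psi_0(\psi-\tilde\psi).\]
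We have $\|\psi-\tilde\psi\|_1\lesssim2^{-l}$, so the second term contributes $\lesssim2^{-l}\|F\|_q$.

Since $|\widehat\psi(\zeta)|\lesssim\min(1,|\zeta|^{-1})$, we can write
\[\tilde\psi(u)=\int_{|\zeta|\leq2^{l-2}}c(\zeta)e^{i\zeta u}\,d\zeta,\qquad\int|c|\lesssim l.\]
Put $F_\zeta(x)=e^{-i\zeta x_1}F(x)$. As the first coordinate of $\gamma(u)$ is $u$,
\[\mu_0[\psi_0\tilde\psi]*F(x)=\int_{|\zeta|\leq2^{l-2}}c(\zeta)e^{i\zeta x_1}\,\mu_0[\psi_0]*F_\zeta(x)\,d\zeta.\]
Each $F_\zeta$ satisfies the support condition in \eqref{eq:KLO}, and $\|F_\zeta\|_q=\|F\|_q$. The lemma follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We may assume that $\|\psi\|_{BV}=1$. The kernel of $\Delta^k_l$ is $2^{ld-k\tau}\check\varphi(2^l\delta_{-k}x)$, so
\[\|\Delta_l^kh\|_1\lesssim\|h\|_1,\qquad\|\Delta^k_lh\|_\infty\lesssim\sup_{S\in\D_{k,l}}\frac1{|S|}\int_S|h|.\]
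The same bounds hold for $\Pi_s^k$, with $l=\lfloor s/2\rfloor$.

Put $j=\max(0,l-s+1)$. Then $l-j\leq s-1$, and hence $i(k-s+1)-j\leq ik-l$ for $1\leq i\leq d$. Thus every rectangle of $\D_{k,l}$ is a union of rectangles of $\D_{k-s+1,j}$. By \eqref{eq:adm},
\begin{equation}\label{eq:sup}
\|\Delta^k_lh_{k-s}\|_\infty\lesssim\min(2^n,1+2^{l-s}),\qquad l\in\Z.
\end{equation}
The same argument applied to $\Pi_s^k$ proves (a).

We next record the orthogonality between scales. Let $\tilde\Delta^k_l$ have the multiplier $\tilde\varphi(2^{-l}\delta_k\xi)$, where $\tilde\varphi$ is smooth, is supported in $\{\frac14\leq|\xi|\leq4\}$, and equals $1$ on the support of $\varphi$. Since $|\delta_{k+1}\xi|\geq2|\delta_k\xi|$, for fixed $l$ and $\xi$ at most five of these multipliers are nonzero. The map $(F_k)\mapsto\sum_k\tilde\Delta^k_lF_k$ is therefore bounded from $\ell^2(L^2)$ to $L^2$, uniformly in $l$. It is also uniformly bounded from $\ell^1(L^1)$ to $L^1$. We interpolate and take $F_k=\mu_k[\psi]*\Delta_l^kh_{k-s}$ to get
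\begin{equation}\label{eq:orth}
\Big\|\sum_k\mu_k[\psi]*\Delta^k_lh_{k-s}\Big\|_q\lesssim\Big(\sum_k\|\mu_k[\psi]*\Delta^k_lh_{k-s}\|_q^q\Big)^{1/q}.
\end{equation}

\emph{Frequencies $l>s/2$.} Here $1+2^{l-s}\leq2\cdot2^{l-s/2}$. We combine Lemma \ref{lem:BV} and \eqref{eq:sup} with the inequality $\|F\|_q\leq\|F\|_\infty^{1/p}\|F\|_1^{1/q}$. This gives
\[\|\mu_k[\psi]*\Delta^k_lh_{k-s}\|_q\lesssim l\,\min(2^{n-l},2^{-s/2})^{1/p}\|h_{k-s}\|_1^{1/q}.\]
Splitting the sum at $l=n+s$, we find
\[\sum_{l\geq1}l\,\min(2^{n-l},2^{-s/2})^{1/p}\lesssim(n+s)^22^{-\frac s{2p}}.\]
Since $(I-\Pi_s^k)h_{k-s}=\sum_{l>s/2}\Delta_l^kh_{k-s}$ in $L^q$, part (b) follows from \eqref{eq:orth}.

\emph{Frequencies $l\leq s/2$.} Suppose that $h_{k-s}$ has mean zero on each $R\in\D_{k-s}$. For $y,y'\in R$ we have $|2^l\delta_{-k}(y-y')|\lesssim2^{l-s}$. The smoothness of the kernel then gives
\[\|\Delta^k_lh_{k-s}\|_1\lesssim2^{l-s}\|h_{k-s}\|_1.\]
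By \eqref{eq:sup}, $\|\Delta^k_lh_{k-s}\|_\infty\lesssim1$. The measure $\mu_k[\psi]$ has bounded mass, so
\[\|\mu_k[\psi]*\Delta^k_lh_{k-s}\|_q\lesssim2^{(l-s)/q}\|h_{k-s}\|_1^{1/q}.\]
We apply \eqref{eq:orth} and sum over $l\leq s/2$ to obtain
\[\Big\|\sum_k\mu_k[\psi]*\Pi_s^kh_{k-s}\Big\|_q\lesssim2^{-\frac s{2q}}\Big(\sum_k\|h_k\|_1\Big)^{1/q}.\]
Since $q<p$, this estimate and (b) prove (c).
\end{proof}

\end{document}
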